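# The Dehn complex and the Milnor K-theory of the complex numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the last homology group of Goncharov's Dehn complex, for real spherical or hyperbolic polytopes of dimension $2n-1$, is an eigenspace of $K_n^M(\mathbf C)$. This establishes one degree of Goncharov's conjecture in every odd dimension. It also identifies the first obstruction to homological stability for the rotation groups made discrete. At the other end of the complex, we show that the volume of any combination of hyperbolic polytopes with zero Dehn invariant is a Borel regulator. Finally, the Cheeger–Chern–Simons classes to which Campbell and Zakharevich reduce the generalized Hilbert's third problem are not injective in odd dimensions $\ge5$, and their conjecture on complexification is false.

## Introduction

Two polyhedra are *scissors congruent* if one can be cut into finitely many pieces which reassemble to the other. Dehn answered Hilbert's third problem by finding an obstruction other than volume, the *Dehn invariant*
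$$D(P)=\sum_{e\ \text{edge of }P}\operatorname{len}(e)\otimes\theta(e).$$
Two questions follow. Which values does $D$ take, and what does it fail to detect? In spherical and hyperbolic $3$-space, Dupont, Parry and Sah answered both in terms of algebraic K-theory [DS, DPS, Dup]. The cokernel of $D$ is an eigenspace of complex conjugation on $K_2(\mathbf C)$, and the kernel is governed by $K_3(\mathbf C)$.

In higher dimensions Dehn invariants can be iterated. For $X=S^{2n-1}$ or $\mathcal H^{2n-1}$, Goncharov assembled them into a chain complex $\mathcal P_*(X)$ in degrees $0,\dots,n-1$. Its homology in degree $n-1$ is the kernel of the Dehn invariant, and its homology in degree $0$ generalizes the cokernel. Below, a superscript $\pm1$ denotes an eigenspace of complex conjugation.

**Conjecture** ([Gon, Conjectures 1.7–1.9]). *There are isomorphisms*
$$H_m\mathcal P_*(S^{2n-1})_{\mathbf Q}\cong \operatorname{gr}^n_\gamma K_{n+m}(\mathbf C)_{\mathbf Q}^{(-1)^n},\qquad H_m\mathcal P_*(\mathcal H^{2n-1})_{\mathbf Q}\cong \operatorname{gr}^n_\gamma K_{n+m}(\mathbf C)_{\mathbf Q}^{(-1)^{n-1}},$$
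*and for $m=n-1$ they carry volume to the regulator.*

Goncharov constructed the map for $m=n-1$ on polytopes with algebraic vertices. Cathelineau proved an analogue of the case $m=0$ over algebraically closed fields [Cat04, Cat07]. Campbell and Zakharevich [CZ] constructed maps into $H_m\mathcal P_*(X)$ from the twisted homology of the isometry group. Kupers, Rudenko and Sierra have studied a parallel complex built from general linear groups, and have computed it for number fields [KRS1, KRS2]. To my knowledge, for real polytopes and $n\geq3$, none of the groups in the conjecture has been identified with K-theory in the literature.

Our main result does this for $m=0$, where the right-hand side is Milnor K-theory. It holds integrally.

**Theorem A.** *For every $n\ge2$ the maps*
$$\theta_1\otimes\dots\otimes\theta_n\mapsto\{e^{i\theta_1},\dots,e^{i\theta_n}\},\qquad \ell\otimes\theta_2\otimes\dots\otimes\theta_n\mapsto\{e^{\ell},e^{i\theta_2},\dots,e^{i\theta_n}\}$$
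*induce isomorphisms*
$$H_0\mathcal P_*(S^{2n-1})\cong K_n^M(\mathbf C)^{(-1)^n},\qquad H_0\mathcal P_*(\mathcal H^{2n-1})\cong K^M_n(\mathbf C)^{(-1)^{n-1}}.$$

This gives an analogue, for compact groups, of the theorem of Nesterenko and Suslin on $GL_n$ [NS].

**Corollary** (Corollary 3.2). *For $n\geq2$ there is a split exact sequence*
$$0\to K_n^M(\mathbf C)^{(-1)^n}\to H_n(SO(2n);\mathbf Z[\tfrac12])\to H_n(SO(2n+1);\mathbf Z[\tfrac12])\to0,$$
*and stabilization is an isomorphism in lower degrees.*

At the other end of the complex, the hypothesis on vertices can be removed from Goncharov's theorem in the hyperbolic case.

**Theorem B.** *Let $n\ge2$, and let $\ker D\subset\mathcal P(\mathcal H^{2n-1})_{\mathbf Q}$ be the kernel of the Dehn invariant. There is a homomorphism*
$$\ker D\to K_{2n-1}(\overline{\mathbf Q})_{\mathbf Q}^{(-1)^{n-1}}$$
*whose composition with the Borel regulator is the volume. In particular, volume takes only countably many values on $\ker D$.*

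The generalized Hilbert's third problem asks whether volume is injective on $\ker D$. Campbell and Zakharevich construct a map
$$\theta\colon H_{2n-1}(I(X);\mathbf Z[\tfrac12]^\sigma)\to H_{n-1}\mathcal P_*(X)$$
which relates volume to the Cheeger–Chern–Simons class $\mathrm{CCS}$. They deduce that the problem would be solved if $\theta$ were surjective and $\mathrm{CCS}$ injective. They also conjecture that $H_*(SO(2n;k);\mathbf Q)$ maps isomorphically onto the Galois-invariant part of $H_*(SO(2n;k(i));\mathbf Q)$ [CZ, Section 5].

**Theorem C.**

1. *For $n\ge3$ and $X=S^{2n-1}$ or $\mathcal H^{2n-1}$, both $\theta$ and $\mathrm{CCS}$ have uncountable kernel.*
2. *For $n\ge1$, the map $H_4(SO(2n;\mathbf R);\mathbf Q)\to H_4(SO(2n;\mathbf C);\mathbf Q)^{+}$ is not surjective.*

*Remark.* These results fall short of the full conjecture. They say nothing about $0<m<n-1$, and they do not decide the generalized Hilbert's third problem. The map in Theorem B is canonical only modulo the kernel of the regulator, which is conjecturally zero.

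*Remark.* Theorem A depends on the archimedean property of $\mathbf R$. Its analogue for a non-archimedean real closed field is false (Remark 3.3). So it does not follow formally from the algebraically closed case.

### Outline of the proof of Theorem A

A nonzero complex number consists of a length and an angle, so a Milnor symbol may contain any number of lengths. The spherical Dehn complex allows no lengths, and the hyperbolic complex allows exactly one. To invert the symbol map we must therefore multiply by a length inside the sum of the two groups $H_0$.

The three-dimensional theory rewrites a product of two lengths in terms of angles. This rule defines a module structure if two identities of weight three hold. The first comes from a single Euclidean triangle. The second is the main point. It is easy to check on a triangle in which the logarithm of a ratio of sides is a nonzero rational multiple of the given length. The five-term relation and the density of $\mathbf Q$ in $\mathbf R$ show that such triangles generate all the others.

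### Organization

Section 1 recalls the Dehn complex and presents $H_0$ by generators and relations. Section 2 proves the two identities. Section 3 proves Theorem A and its consequences. Sections 4 and 5 prove Theorems B and C, and are independent of Sections 2 and 3.

### Notation and conventions

All groups are **discrete**. We write $A_{\mathbf Q}=A\otimes\mathbf Q$. The group $I(X)$ is the orthogonal group of the quadratic form defining $X$, and a superscript $\sigma$ on coefficients denotes the twist by the determinant. Spherical scissors congruence groups are always **reduced**, that is, taken modulo suspensions. The groups $K_n^M(\mathbf C)$ are $\mathbf Q$-vector spaces for $n\ge2$ [BT].

## 1. Scissors congruence groups and the Dehn complex

### 1.1. Definitions

Let $X^d$ be $S^d$ or $\mathcal H^d$. We use the following presentation of the scissors congruence group $\mathcal P(X^d)$; see [Dup, Chapter 2] and [CZ, Appendix A]. It is generated by tuples $(x_0,\dots,x_d)$ of points, thought of as oriented simplices. The relations are:

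- a tuple lying in a hyperplane is zero;
- the alternating sum of the faces of a $(d+2)$-tuple is zero;
- an isometry acts by its orientation character.

Length and angle give $\mathcal P(\mathcal H^1)=\mathbf R$ and $\mathcal P(S^1)=\mathbf R/\pi\mathbf Z$.

The Dehn invariant of a simplex in $X^{2n-1}$ has components
$$\sum_{\dim F=2j-1}[F]\otimes[F^\perp]\ \in\ \mathcal P(X^{2j-1})\otimes\mathcal P(S^{2(n-j)-1}),\qquad 1\le j\le n-1,$$
where $F^\perp$ is the normal angle at the face $F$.

**Definition 1.1.** The *Dehn complex* of $X=X^{2n-1}$ has terms
$$\mathcal P_m(X)=\bigoplus_{\substack{n_1+\dots+n_{n-m}=n\\ n_i\ge1}}\mathcal P(X^{2n_1-1})\otimes\mathcal P(S^{2n_2-1})\otimes\dots\otimes\mathcal P(S^{2n_{n-m}-1}).$$
Its differential is the alternating sum of the Dehn invariants of the factors.

### 1.2. Dimension three

Set
$$R=\mathbf R,\qquad U=\mathbf R/\pi\mathbf Q,\qquad V=\mathbf C^\times_{\mathbf Q}.$$
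We write $V$ additively and identify it with $R\oplus U$ by $z\mapsto\rho(z)+\alpha(z)$, where $\rho(z)=\log|z|$ and $\alpha(z)=\arg z$. The rational Milnor ring is
$$K=\Lambda^*V/(w(z):z\ne0,1),\qquad w(z)=z\wedge(1-z).$$
Complex conjugation acts by $+1$ on $R$ and by $-1$ on $U$. So the $(-1)^n$-eigenspace of $K_n$ is spanned by the symbols with an even number of entries in $R$, and the other eigenspace by those with an odd number.

The tensor product of a divisible group and a torsion group vanishes. Hence for $n\geq2$,
$$\mathcal P_0(S^{2n-1})=U^{\otimes n},\qquad \mathcal P_0(\mathcal H^{2n-1})=R\otimes U^{\otimes(n-1)}.$$

The only geometric input to Theorem A is its case $n=2$.

**Theorem 1.2** (Dupont–Sah, Dupont–Parry–Sah, Sah; see [DS, DPS, Sah] and [Dup, Chapters 7–9]). *The following sequences are exact, where the second map in each is the symbol:*
$$\mathcal P(S^3)\xrightarrow{D}U\otimes U\to K_2^{+}\to0,\qquad \mathcal P(\mathcal H^3)\xrightarrow{D}R\otimes U\to K_2^{-}\to0.$$

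The spherical sequence is usually stated for the unreduced group, with middle term $\mathbf R\otimes\mathbf R/\pi\mathbf Z$. The form above follows, because the symbol kills $\pi\otimes\theta$.

### 1.3. A quadratic algebra and a module

Let
$$J^+=\ker(U\otimes U\to K_2),\qquad J^-=\ker(R\otimes U\to K_2).$$

**Definition 1.3.** Let $A=T(U)/(J^+)$ be the quadratic algebra defined by $J^+$. Let $M=(R\otimes A)/(J^-\cdot A)$, a right $A$-module, graded so that $R$ has degree $1$.

Since $u\otimes u\in J^+$ for all $u$, the algebra $A$ is graded-commutative.

**Lemma 1.4.** *For $n\ge2$ we have $H_0\mathcal P_*(S^{2n-1})=A_n$ and $H_0\mathcal P_*(\mathcal H^{2n-1})=M_n$.*

*Proof.* Each summand of $\mathcal P_1(X)$ has one three-dimensional factor, and its other factors are one-dimensional. Up to sign, the differential applies $D$ to the three-dimensional factor. By Theorem 1.2, the image of the summand is the subspace with $J^+$ in the corresponding two adjacent positions. The exception is a hyperbolic three-dimensional factor, which gives $J^-$ in the first two positions. These are the defining relations of $A_n$ and $M_n$. ∎

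## 2. Multiplying lengths

### 2.1. The Steinberg relation in polar coordinates

The component of $w(z)$ in $\Lambda^2R\oplus\Lambda^2U$ is
$$\rho(z)\wedge\rho(1-z)+\alpha(z)\wedge\alpha(1-z).$$
Its component in $R\otimes U$ is
$$o(z)=\rho(z)\otimes\alpha(1-z)-\rho(1-z)\otimes\alpha(z).$$
Replacing $z$ by $\bar z$ fixes the first component and negates the second. So both components vanish in $K_2$, and

$$J^-\text{ is spanned by the elements }o(z).\tag{2.1}$$

By Theorem 1.2, the map $A_2\to K_2^+$ is an isomorphism. This allows the following definition.

**Definition 2.1.** For $r,r'\in R$, let $[r,r']\in A_2$ be the preimage of $\{e^r,e^{r'}\}$.

The bracket is $\mathbf Q$-bilinear and alternating, and its values are central in $A$. The vanishing of the first component of $w(z)$ says that
$$[\rho(z),\rho(1-z)]=-\alpha(z)\,\alpha(1-z).\tag{2.2}$$
This relation between the sides and angles of a triangle underlies Mather's proof that $H_2(SU(2))$ is generated by classes from the circle (see [Dup]).

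### 2.2. The hyperbolic identity

**Proposition 2.2.** *For all $r,r'\in R$ we have $r\otimes[r,r']=0$ in $M_3$.*

*Proof.* Dividing $r$ and $r'$ by $N$ divides the expression by $N^3$. We may therefore assume that $1$, $e^r$ and $e^{r'}$ satisfy the strict triangle inequalities. Choose $z$ with $\rho(z)=r$ and $\rho(1-z)=r'$, and put $a=\alpha(z)$ and $b=\alpha(1-z)$.

Since $o(z)=0$ in $M$, we have $r\otimes b=r'\otimes a$. By (2.2),
$$r\otimes[r,r']=r\otimes ba=(r\otimes b)a=r'\otimes a^2=0.\qquad∎$$

### 2.3. The spherical identity

We use the five-term relation. For distinct $x,y\in\mathbf C\setminus\{0,1\}$,
$$w(x)-w(y)+w\!\left(\frac yx\right)-w\!\left(\frac{1-x^{-1}}{1-y^{-1}}\right)+w\!\left(\frac{1-x}{1-y}\right)=0\quad\text{in }\Lambda^2V.\tag{2.3}$$
This is checked by expanding in terms of $x,\ y,\ 1-x,\ 1-y$ and $x-y$. Taking components shows that the same relation holds for $o$.

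**Lemma 2.3.** *Fix a nonzero real number $r$. Then $J^-$ is spanned by the elements $o(z)$ for which $\rho(z)$ is a nonzero rational multiple of $r$.*

*Proof.* Let $J_r\subset J^-$ be the span of these elements.

First let $u\ne1$ be a complex number of modulus $1$. On the circle $|x|=e^r$ consider the function
$$h(x)=\log|1-x|-\log|1-ux|.$$
It is continuous, because $e^r\ne1$. On this circle $|1-x|$ has a strict minimum at $x=e^r$. Hence $h(e^r)<0$ and $h(u^{-1}e^r)>0$. The image of $h$ thus contains an open interval, and we can choose $x$ so that $h(x)$ is a nonzero rational multiple of $r$.

Apply (2.3) with $y=ux$. The values of $\rho$ on the five arguments are
$$r,\quad r,\quad 0,\quad h(x),\quad h(x).$$
Four of the five terms lie in $J_r$. So the remaining term $o(u)$ lies in $J_r$ as well.

Now let $z$ be arbitrary. If $z$ is real then $o(z)=0$. Otherwise apply (2.3) with $x=z$ and $y=\bar z$; this is Lobachevsky's decomposition of an ideal tetrahedron. The first two terms give $2\,o(z)$, and the last three arguments have modulus $1$. So $o(z)\in J_r$, and the lemma follows from (2.1). ∎

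**Proposition 2.4.** *If $r\in R$ and $\sum r_i\otimes u_i\in J^-$, then $\sum[r,r_i]\,u_i=0$ in $A_3$.*

*Proof.* We may assume that $r\neq0$. By Lemma 2.3 it suffices to treat $o(z)$ with $\rho(z)=qr$ for some $q\in\mathbf Q^\times$. Multiplying by $q$, we may replace $r$ by $\rho(z)$. By (2.2) the expression is then
$$[\rho(z),\rho(z)]\,\alpha(1-z)-[\rho(z),\rho(1-z)]\,\alpha(z)=\alpha(z)\,\alpha(1-z)\,\alpha(z),$$
which is zero. ∎

## 3. Proof of Theorem A

Put $W=A\oplus M$, and let $\varphi\colon W\to K$ be the symbol map. It sends $A$ into the span of the symbols with an even number of lengths, and $M$ into the span of those with an odd number. By Lemma 1.4, Theorem A follows from the next statement.

**Theorem 3.1.** *The map $\varphi\colon W\to K$ is an isomorphism.*

*Proof.* For $u\in U$ and $r\in R$, define operators on $W$ by
$$\begin{aligned}
L_u(a)&=ua, & L_u(r'\otimes a)&=-\,r'\otimes ua,\\
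L_r(a)&=r\otimes a, & L_r(r'\otimes a)&=[r,r']\,a.
\end{aligned}$$

*The operators are well defined.* Consider a relation $\sum r_i\otimes u_ia$ of $M$, where $\sum r_i\otimes u_i\in J^-$. The operator $L_u$ sends it to $\sum r_i\otimes u_i(ua)$, which is again a relation. The operator $L_r$ sends it to $\sum[r,r_i]u_i\,a$, which vanishes by Proposition 2.4.

*They define an action of $\Lambda^*V$.* Clearly $L_u^2=0$. The operator $L_uL_r+L_rL_u$ sends $a$ to
$$-r\otimes ua+r\otimes ua=0,$$
and it sends $r'\otimes a$ to
$$u[r,r']a-[r,r']ua=0.$$
The operator $L_r^2$ sends $a$ to $[r,r]a=0$. It sends $r'\otimes a$ to $r\otimes[r,r']a$, which vanishes by Proposition 2.2. Thus $L_v=L_r+L_u$ has square zero for every $v=r+u\in V$.

The resulting $\Lambda^*V$-module is generated by $1\in A_0$. Indeed, the operators $L_u$ produce $A$, and one further operator $L_r$ produces $M$.

*The action factors through $K$.* The element $w(z)$ is central in $\Lambda^*V$, so it suffices to check that it kills the generator. We have
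$$L_zL_{1-z}(1)=\bigl([\rho(z),\rho(1-z)]+\alpha(z)\alpha(1-z)\bigr)+o(z).$$
The first term vanishes by (2.2), and the second vanishes in $M$.

We obtain a surjection $\psi\colon K\to W$ given by $\psi(\kappa)=\kappa\cdot1$. The four defining formulas show that $\varphi(L_vx)=v\,\varphi(x)$ for all $v\in V$ and $x\in W$. Since $\varphi(1)=1$, it follows that $\varphi\psi=\mathrm{id}$. Hence $\psi$ is bijective, with inverse $\varphi$. ∎

In particular, $\bigoplus_nK_n^M(\mathbf C)_{\mathbf Q}^{(-1)^n}$ is a quadratic algebra. Its generators are the angles, and its relations are the Dehn invariants of spherical tetrahedra.

**Corollary 3.2.** *For $n\ge2$,*
$$H_n(O(2n);\mathbf Z[\tfrac12]^\sigma)\cong K_n^M(\mathbf C)^{(-1)^n},\qquad H_n(O(2n-1,1);\mathbf Z[\tfrac12]^\sigma)\cong K_n^M(\mathbf C)^{(-1)^{n-1}}.$$
*The map $H_i(SO(2n);\mathbf Z[\tfrac12])\to H_i(SO(2n+1);\mathbf Z[\tfrac12])$ is an isomorphism for $i<n$. For $i=n$ it is split surjective, with kernel $K_n^M(\mathbf C)^{(-1)^n}$.*

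*Proof.* By [CZ, Section 4], which extends [Cat03], the group $H_i(I(X^{2n-1});\mathbf Z[\frac12]^\sigma)$ vanishes for $i<n$. For $i=n$ it is $H_0\mathcal P_*(X)\otimes\mathbf Z[\frac12]$. With Theorem A this gives the first assertion.

After inverting $2$, the homology of $SO(2n)$ is the direct sum of the untwisted and twisted homology of $O(2n)$. The twisted summand dies in $SO(2n+1)$, where conjugation by a reflection of $\mathbf R^{2n}$ is induced by an inner automorphism. Since $O(2n+1)=SO(2n+1)\times\{\pm1\}$, the map on the untwisted summand is stabilization from $O(2n)$ to $O(2n+1)$. This is an isomorphism in degrees below $2n$ by [Sah]. ∎

*Remark 3.3.* Let $k$ be a non-archimedean real closed field, and extend its natural valuation to $k(i)$. Let $\Gamma$ be the value group and $\kappa$ the residue field. A choice of splitting gives the usual residue homomorphism
$$K^M_*(k(i))_{\mathbf Q}\to K^M_*(\kappa)_{\mathbf Q}\otimes\Lambda^*\Gamma.$$
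Elements of norm one are units, so their symbols land in $K^M_*(\kappa)_{\mathbf Q}$. If $t\in k$ is a nonzero infinitesimal, then $\{t,2\}$ is conjugation-invariant and has a nonzero component in $\kappa^\times_{\mathbf Q}\otimes\Gamma$. So angles do not even generate $K_2(k(i))^+_{\mathbf Q}$.

## 4. Volumes on the kernel of the Dehn invariant

Call an element of $\mathcal P(\mathcal H^{2n-1})_{\mathbf Q}$ *algebraic* if it is a combination of simplices whose vertices have algebraic coordinates.

**Theorem 4.1** ([Gon, Theorem 1.6]). *There is a homomorphism from the space of algebraic elements of $\ker D$ to $K_{2n-1}(\overline{\mathbf Q})_{\mathbf Q}^{(-1)^{n-1}}$ whose composition with the suitably normalized Borel regulator is the volume.*

We reduce to this case by deformation. Rigidity arguments of this kind go back to Cheeger and Simons [CS], and for $n=2$ the result is due to Dupont and Sah [DS].

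**Proposition 4.2.** *Every $\xi\in\ker D$ has the same volume as an algebraic element of $\ker D$.*

*Proof.* Write $\xi=\sum\varepsilon_i\Delta_i$, with $\varepsilon_i\in\mathbf Q$ and $\Delta_i$ nondegenerate and positively oriented. For a face $F$ of $\Delta_i$, put $\varepsilon_F=\varepsilon_i$.

Fix $j$ with $1\le j\le n-1$, and consider the faces of dimension $2j-1$. Among their normal angles choose a basis $[F_1^\perp],\dots,[F_s^\perp]$ of the span in $\mathcal P(S^{2(n-j)-1})_{\mathbf Q}$. Then
$$[F^\perp]=\sum_km_{Fk}[F_k^\perp],\qquad m_{Fk}\in\mathbf Q,\tag{4.1}$$
and the vanishing of $D\xi$ gives
$$\sum_F\varepsilon_Fm_{Fk}[F]=0\quad\text{for all }k.\tag{4.2}$$
Conversely, (4.1) and (4.2) for all $j$ imply $D\xi=0$, whether or not the $[F_k^\perp]$ are independent.

Each of these finitely many relations is a finite combination of the defining relations in §1.1. Record the following data:

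- the vertices of the $\Delta_i$;
- isometric copies of their faces and normal angles in the standard spaces;
- all points and isometries occurring in these combinations.

Nondegeneracy of the $\Delta_i$, and validity of the chosen combinations, are guaranteed by finitely many conditions on these data that are semialgebraic over $\mathbf Q$. Let $Z$ be the set of all data satisfying the same conditions. Every $z\in Z$ gives an element $\xi(z)$ satisfying (4.1) and (4.2) with the same coefficients. Hence $D\xi(z)=0$.

The connected component of $Z$ containing the original data is defined over the real algebraic numbers. By Tarski's theorem it contains an algebraic point. Join the two points by a piecewise smooth path in $Z$. Along this path Schläfli's formula reads
$$d\operatorname{vol}\xi=-\frac1{2n-2}\sum_{\operatorname{codim}F=2}\varepsilon_F\operatorname{vol}(F)\,d\theta_F.$$
By (4.1) with $j=n-1$, the continuous function $\theta_F-\sum_km_{Fk}\theta_{F_k}$ takes values in $\pi\mathbf Q$, so it is constant. The sum above therefore equals
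$$\sum_k\Bigl(\sum_F\varepsilon_Fm_{Fk}\operatorname{vol}(F)\Bigr)d\theta_{F_k},$$
which vanishes by (4.2). So volume is constant along the path. ∎

*Proof of Theorem B.* By Theorem 4.1 and Proposition 4.2, $\operatorname{vol}(\ker D)$ lies in the image of the regulator on $K_{2n-1}(\overline{\mathbf Q})_{\mathbf Q}^{(-1)^{n-1}}$, which is a countable group. Choose a linear section of the regulator over its image. Use Goncharov's map on the algebraic elements, and use this section composed with volume on a complement. ∎

## 5. Cheeger–Chern–Simons classes

### 5.1. Classes with values in differential forms

Let $\Omega^k=\Omega^k_{\mathbf R/\mathbf Q}$. Let $G=I(X^{2n-1})$, with Lie algebra $\mathfrak g$. Applying $d$ to matrix entries gives a $1$-cocycle
$$G\to\mathfrak g\otimes_{\mathbf R}\Omega^1,\qquad g\mapsto dg\,g^{-1}.$$
Substitute this cocycle into the Pfaffian and into the trace form, using cup products and the wedge product of forms. This gives classes
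$$e\in H^n(G;(\Omega^n)^\sigma),\qquad p\in H^2(G;\Omega^2).$$

Split $\mathbf R^{2n}$ into $n$ coordinate planes, the first of which defines a geodesic $X^1\subset X$. Let $T_j$ be the connected group of isometries of the $j$-th plane, and let $T=\prod T_j$. If the $T_j$-component of $t\in T$ has first column $(c,s)$, put
$$\omega_j(t)=c\,ds-s\,dc.$$
This equals $ds/c$ when $c\neq0$. The $\omega_j\in H^1(T;\Omega^1)$ commute under the product above, since both their degrees are odd. Direct calculation gives
$$e|_T=\pm\,\omega_1\cdots\omega_n,\qquad p|_T=\sum_j\pm2\,\omega_j^2.$$

**Lemma 5.1.** *Let $t_1,\dots,t_k\in T$, where each $t_i$ lies in one factor, has first column $(c_i,s_i)$ with $c_i\ne0$, and exactly $m_j$ of the $t_i$ lie in $T_j$. On the Pontryagin product $t_1\wedge\dots\wedge t_k\in H_k(T)$, the monomial $\prod\omega_j^{m_j}$ takes the value*
$$\pm\Bigl(\prod_jm_j!\Bigr)\frac{ds_1\wedge\dots\wedge ds_k}{c_1\cdots c_k}.$$
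*Every other monomial of degree $k$ takes the value $0$.*

*Proof.* The value of $\omega_{j_1}\cdots\omega_{j_k}$ is, up to a fixed sign,
$$\sum_{\tau\in\Sigma_k}\operatorname{sgn}(\tau)\,\omega_{j_1}(t_{\tau1})\wedge\dots\wedge\omega_{j_k}(t_{\tau k}).$$
A term vanishes unless $t_{\tau i}\in T_{j_i}$ for all $i$, and all the remaining terms are equal. ∎

If the $s_i$ are taken from a transcendence basis of $\mathbf R$ contained in $(0,1)$, the lemma produces uncountably many linearly independent values.

### 5.2. Proof of Theorem C(1)

We first construct uncountably many classes in $H_{2n-1}(G;\mathbf Z[\frac12]^\sigma)$.

*Suppose that $n=2k+1\ge3$.* The class $e\,p^k$ has degree $2n-1$. Its restriction to $T$ contains the monomial $\omega_1\cdots\omega_{n-1}\omega_n^{\,n}$ with nonzero coefficient. Take one element from each of $T_1,\dots,T_{n-1}$ and $n$ elements from $T_n$. By Lemma 5.1, their Pontryagin products give uncountably many distinct classes.

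*Suppose that $n=2k+4\ge4$.* Let $U(1)\times SU(2)$ act on the last two planes, viewed as $\mathbf C^2$, and put
$$T'=T_1\times\dots\times T_{n-2}\times U(1).$$
Choose a torsion-free cocompact arithmetic group $\Gamma\subset SL_2(\mathbf C)$ defined by a quaternion algebra over a cubic field with one real place, at which the algebra is ramified. The real place gives a homomorphism $\Gamma\to SU(2)$. The fundamental class of $\mathcal H^3/\Gamma$ then gives a class $b\in H_3(SU(2))$.

Choose a field embedding $\iota\colon\mathbf R\to\mathbf C$ carrying the real place to the complex one. Let $\beta\in H^3(G;\mathbf R)$ be the pullback, along $\iota$, of the degree-three Borel class of $GL_{2n}(\mathbf C)$. Then $\beta(b)$ is a nonzero multiple of the volume of $\mathcal H^3/\Gamma$.

The Borel class is continuous and vanishes on diagonal tori. The continuous cohomology of $SL_2(\mathbf C)$ vanishes in degrees $1$ and $2$. So the restriction of $\beta$ to $T'\times SU(2)$ is pulled back from $SU(2)$. Hence, for $t\in H_{2n-4}(T')$,
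$$\langle e\,p^k\cup\beta,\ t\times b\rangle=\pm\langle e\,p^k,t\rangle\otimes\beta(b).$$
On $T'$ we have $\omega_{n-1}=\omega_n=:\omega$, and $e\,p^k$ contains $\omega_1\cdots\omega_{n-2}\,\omega^{n-2}$ with nonzero coefficient. The computation of Lemma 5.1, applied to $T'$, again gives uncountably many distinct classes $t\times b$.

*These classes lie in both kernels.* They all come from a subgroup preserving $X^1$. By [CZ, Section 4], the map $\theta$ sends a chain to a sum of simplices whose vertices are translates of an arbitrary base point. If the base point lies in $X^1$, all these simplices are degenerate. So $\theta$ kills the classes.

In the hyperbolic case $\mathrm{CCS}=\operatorname{vol}\circ\,\theta$ by [CZ, Section 5], so $\mathrm{CCS}$ kills them too.

In the spherical case each class is represented by a flat bundle on a torus, or on the product of a torus with $\mathcal H^3/\Gamma$. Moving one $t_i$ continuously to the identity deforms this bundle to one pulled back from a manifold of lower dimension. Cheeger–Chern–Simons classes of degree greater than one are constant under deformation of flat bundles [CS]. So $\mathrm{CCS}$ vanishes on these classes. ∎

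### 5.3. Proof of Theorem C(2)

The construction of §5.1 over $\mathbf C$ gives a class
$$p\in H^2(SO(2n;\mathbf C);\Omega^2\otimes_{\mathbf R}\mathbf C).$$
Its imaginary part $\gamma$ vanishes on $SO(2n;\mathbf R)$ and changes sign under complex conjugation. So $\gamma^2$ is conjugation-invariant and also vanishes on $SO(2n;\mathbf R)$.

On $SO(2;\mathbf C)\cong\mathbf C^\times$, write $dz/z=\mu+i\nu$. Then $p=2(\mu+i\nu)^2$, so $\gamma^2=16\mu^2\nu^2$. Choose positive reals $r_1,r_2$ and complex numbers $u_1,u_2$ of modulus one, with $r_1,r_2,\operatorname{Im}u_1,\operatorname{Im}u_2$ algebraically independent. We have $\nu(r_i)=0$ and $\mu(u_i)=0$. As in Lemma 5.1, $\gamma^2$ is therefore nonzero on
$$c=r_1\wedge r_2\wedge u_1\wedge u_2.$$
The class $c+\bar c$ is conjugation-invariant, and $\gamma^2(c+\bar c)=2\gamma^2(c)\neq0$. So it does not come from $SO(2n;\mathbf R)$. ∎
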